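\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\PGL}{\mathbf{PGL}}
\newcommand{\Gr}{\mathbf{Gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\off}{\operatorname{off}}
\newcommand{\ad}{\operatorname{ad}}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Def}{Definition}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Rational moduli of complete intersections in many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that for fixed $r$ and $d\ge19$ the moduli space of complete intersections of $r$ hypersurfaces of degree $d$ in $\PP^{n-1}$ is rational for all sufficiently large $n$ prime to $rd$. For a single hypersurface the same holds in every degree $d\ge16$. The normal forms behind these results come from a covariant which we obtain by averaging a product of four exterior monomials over the unitary group.
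\end{abstract}
\maketitle

\section{Introduction}

Let $\Gr_r(S^d\C^n)$ be the Grassmannian of $r$-dimensional spaces of forms of degree $d$ in $n$ variables, and set
$$M(n,d,r):=\Gr_r(S^d\C^n)/\PGL_n .$$
For $r=1$ this is the moduli space of hypersurfaces of degree $d$ in $\PP^{n-1}$, and for $r<n$ that of complete intersections of $r$ such hypersurfaces. The following question is classical (see the survey \cite{Do}):

{\em Which of the spaces $M(n,d,r)$ are rational?}

Quotients are understood birationally: $X/G$ is any variety whose function field is the field of rational $G$-invariants on $X$. Thus the question is whether this field is purely transcendental.

We fix the degree and let the number of variables grow.

\begin{Th}\label{hyp}
Let $d\ge16$. For all sufficiently large $n$ prime to $d$, the moduli space of hypersurfaces of degree $d$ in $\PP^{n-1}$ is rational.
\end{Th}

This is the first case of our main result:

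\begin{Th}\label{main}
Suppose that $r=1$ and $d\ge16$, or that $r\ge2$ and $d\ge19$. There is an $n_0=n_0(d,r)$ such that $M(n,d,r)$ is rational over $\Q$ for all $n\ge n_0$ prime to $rd$.
\end{Th}

Equations of higher degree may be added freely:

\begin{Th}\label{ci}
Let $n,d,r$ be as in Theorem~\ref{main}, and let
$$d=d_1=\dots=d_r<d_{r+1}\le\dots\le d_l,\qquad l<n.$$
Then the moduli space of complete intersections of multidegree $(d_1,\dots,d_l)$ in $\PP^{n-1}$ is rational over $\Q$.
\end{Th}

The spaces $M(2,d,1)$ are rational by Katsylo and Bogomolov \cite{Ka,BK}. For plane curves, after work of Shepherd-Barron \cite{SB} and Katsylo, rationality was proved for all but fifteen degrees by B\"ohning, Graf von Bothmer and Kr\"oker \cite{BB,BBK}. Cubic surfaces and pencils of quadrics are classical. When $n$ is prime to $rd$, {\em stable} rationality follows from Hilbert's Theorem~90; see \cite{BBB} for bounds, linear in $n$, on the number of variables that have to be added to a quotient by $\SL_n$. We know of no published rationality result for a fixed $d\ge3$ and large $n$.

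Our theorems do not answer the question in full. We do not treat smaller degrees, and we do not compute $n_0$. Nor do we treat $n$ having a common factor with $rd$, where even stable rationality is tied to the open problem on invariants of matrices \cite{CS}.

The proof uses relative sections, for which we adopt the name from \cite{Za}.

\begin{Def}
Let $G$ act on $X$. A {\em normal form} for this action is a subgroup $H\subset G$ together with a locally closed $H$-stable subvariety $W\subset X$ such that $GW$ is dense and each $G$-orbit meets $W$ in at most one $H$-orbit.
\end{Def}

In this situation $X/G$ is birational to $W/H$. In \S\ref{normal} we reduce the theorems to the existence of a covariant, with values in linear forms, which is affine along the forms divisible by $x^{d-1}$. This is a version of Shepherd-Barron's method of covariants \cite{SB}. The difficulty is to find such a covariant when $n$ is much larger than $d$.

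In \S\ref{mono} we map the forms to a product of four exterior algebras, as in the definition of Cayley's first hyperdeterminant. There the affine property is automatic. In \S\ref{average} we show by Laplace's method that suitable vectors of this algebra have a nonzero average over $U(n)$. For high tensor powers of a fixed vector, Laplace's method is used in this way in \cite{FW}. Here the group grows with the degree of the covariant, and the oscillation of the integrand does not disappear in the limit. We control it by a central limit theorem. The covariant is constructed in \S\ref{cov}.

\section{Notation.}

Throughout, $d$ and $r$ are as in Theorem~\ref{main}, and $n$ is large and prime to $rd$. The positive constants $c,C$, and those implied by $O(\cdot)$, depend only on $d$ and $r$.

Let $E=\C^n$ have the basis $y_s$, $s\in\Z/n$, and let $F=\C^r$ have the basis $u_1,\dots,u_r$. Set
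$$V:=S^dE\otimes F,\qquad G:=\GL(E)\times\GL(F),\qquad L_x:=x^{d-1}E\otimes F\quad(0\ne x\in E).$$
Then $M(n,d,r)=V/G$, and the subgroup $Z=\{(z,z^{-d}):z\in\C^*\}$ of $G$ acts trivially.

The two bases are orthonormal, and all tensor spaces carry the induced Hermitian metrics. We write $\|\cdot\|$, $\|\cdot\|_2$, $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms. Elements of $\GL(E)$ and of its Lie algebra act on tensor spaces without change of name; the norm of such an element alone is its norm on $E$. The matrix units are $E_{st}$. Weights refer to the diagonal torus $T\subset U(n)$. The weight of $y_s$ is $e_s$, and $\one=\sum e_s$. Finally,
$$\off(g):=\Big(\sum_{s\ne t}|g_{st}|^2\Big)^{1/2}.$$

\section{The normal form attached to a covariant.}\label{normal}

The following proposition will be proved in \S\ref{cov}.

\begin{Prop}\label{exists}
There is a polynomial map $\varphi\colon V\to E$, defined over $\Q$, such that:
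\begin{enumerate}
\item $\varphi$ is $G$-equivariant up to a character of $G$;
\item for every $x$, the map $\varphi$ is affine on each coset of $L_x$;
\item $\varphi(f+L_x)=E$ for some $f$ and $x$.
\end{enumerate}
\end{Prop}

By (1) we may take $x=y_1$ in (3). Set
$$L:=L_x\subset L':=x^{d-3}S^3E\otimes F,\qquad H:=\{g\in\GL(E):gx=x\}\times\GL(F).$$

\begin{Lemma}\label{free}
The group $H$ acts generically freely on $V/L'$.
\end{Lemma}

\begin{proof}
Let $1\ne h=(g,\gamma)\in H$. If $g$ is scalar, then $g=1$, and $h-1$ has rank at least $\dim S^dE$ on $V$. Otherwise choose $\ell\in E$ with $g\ell\notin\C\ell$, and an eigenvector $u$ of $\gamma$. If $h$ fixes $\ell^{d-7}p\otimes u$ with $p\in S^7E$, then $(g\ell)^{d-7}$ divides $p$. Since $d-7>7$, this forces $p=0$.

In both cases $h-1$ has rank at least $\dim S^7E-\dim L'>\dim H$ on $V/L'$. Hence the variety of pairs $(h,v)$ with $h\ne1$ and $hv=v$ has smaller dimension than $V/L'$.
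\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{ci}]
The open set $\{\varphi\ne0\}$ is a homogeneous fibre bundle over $\PP(E)$ with fibre
$$W:=\{f\in V:0\ne\varphi(f)\in\C x\}.$$
The stabilizer of $\C x$ is the connected group $HZ$. Hence $W$ is irreducible and $(W,H)$ is a normal form.

Let $V^\circ$ be the set of $f$ with $\varphi(f+L)=E$. It is nonempty, open, $H$-stable and a union of cosets of $L$. The subset of $V^\circ$ where $\varphi\in\C x$ is an affine bundle over the image of $V^\circ$ in $V/L$, and $W\cap V^\circ$ is open and dense in each of its fibres.

The group $H$ is an extension of $\GL_{n-1}\times\GL_r$ by a vector group. So it is a rational variety, and its torsors over fields are trivial. By Lemma~\ref{free}, some dense open subset of $V/L'$ is equivariantly isomorphic over $\Q$ to $H\times Y$. We may assume that it lies in the image of $V^\circ$.

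Let $\Sigma$ be the part of $W\cap V^\circ$ lying over $\{1\}\times Y$. Then $(\Sigma,\{1\})$ is a normal form for $V$, and the points of $\Sigma$ have stabilizer $Z$. Moreover, $\Sigma$ is birational to $Y\times\mathbb A^N$ with
$$N\ge\dim L'/L=r\tbinom{n+2}3-rn\ge\dim H.$$
Since $Y\times\mathbb A^{\dim H}$ is birational to $V/L'$, the variety $\Sigma$ is rational over $\Q$. This proves Theorem~\ref{main}, and with it Theorem~\ref{hyp}.

For Theorem~\ref{ci}, a unique projective transformation moves the space of equations of degree $d$ of a general complete intersection to a member of $\Sigma$. The remaining equations are chosen degree by degree, modulo the ideal of the previous ones. They are parametrized birationally by a tower of Grassmann bundles of vector bundles over $\Sigma$, and this tower is rational.
\end{proof}

\section{A product of four exterior monomials.}\label{mono}

Write $d=a_1+a_2+a_3+a_4$, where
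$$(a_1,a_2,a_3,a_4):=\begin{cases}(4,4,4,d-12)&\text{if }r=1,\\(4,5,5,d-14)&\text{if }r\ge2.\end{cases}$$
Set $S_1:=S^{4}E\otimes F$ and $S_\nu:=S^{a_\nu}E$ for $\nu=2,3,4$. With the factorwise exterior product,
$$\A:=\bigoplus_k\A_k,\qquad\A_k:=\textstyle\bigwedge^kS_1\otimes\bigwedge^kS_2\otimes\bigwedge^kS_3\otimes\bigwedge^kS_4,$$
is a commutative algebra, because the four signs cancel. Let $\iota\colon V\to\A_1$ be the equivariant linear map with
$$\iota(\ell^d\otimes u)=(\ell^{4}\otimes u)\otimes\ell^{a_2}\otimes\ell^{a_3}\otimes\ell^{a_4}.$$
We call these elements of $\A_1$ {\em pure}.

\begin{Lemma}\label{square}
For every $x$ we have $\iota(L_x)\,\iota(L_x)=0$. In particular, pure elements have square zero.
\end{Lemma}

\begin{proof}
By the Leibniz rule, $\iota(x^{d-1}y\otimes u)$ is a sum of decomposable tensors in each of which at least two of the last three factors are powers of $x$. In a product of two such tensors, one factor is $x^{a_\nu}\wedge x^{a_\nu}=0$.
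\end{proof}

Put $m:=\lfloor n/100\rfloor$. Choose distinct even integers
$$\alpha_p,\ \alpha'_p,\ \beta_p,\ \beta'_p,\ \gamma_p\quad(1\le p\le m),\qquad\zeta_2,\dots,\zeta_r$$
in the interval $(0,n/3)$, and let $A$ be the set of the first $5m$ of them. A {\em cell} is a quadruple $\kappa=(i,p,p',p'')$ with $i\in\Z/n$ and $1\le p,p',p''\le m$. To it we attach two pairs of triples in $\Z/n$:
\begin{align*}
+:&\quad i+\{\alpha_p,\beta_{p'},\gamma_{p''}\},\quad i+\{\alpha'_p,\beta'_{p'},\gamma_{p''}\};\\
-:&\quad i+\{\alpha_p,\beta'_{p'},\gamma_{p''}\},\quad i+\{\alpha'_p,\beta_{p'},\gamma_{p''}\}.
\end{align*}

Suppose that a sign $\varepsilon_\kappa$ is chosen for each cell. Let $\Lambda_i$ consist of all subsets of $i+A$ with at most two elements, together with the pair of triples of sign $\varepsilon_\kappa$ for each cell with first entry $i$. Let $\Lambda'_i$ consist of the sets $\sigma$ and $\sigma\cup\{i+\zeta_b\}$ with $\sigma\in\Lambda_i$ and $2\le b\le r$. Both families are closed under taking subsets. With $y_\sigma:=\prod_{s\in\sigma}y_s$, define
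\begin{align*}
M_1&:=\{y_i^{4-|\sigma|}y_\sigma\otimes u_b: i\in\Z/n,\ \sigma\in\Lambda_i,\ 1\le b\le r\},\\
M_\nu&:=\{y_i^{a_\nu-|\tau|}y_\tau: i\in\Z/n,\ \tau\in\Lambda'_i\}\qquad(\nu=2,3,4).
\end{align*}

By the choice of the $a_\nu$, each listed monomial contains $y_i$, and its indices lie in $i+[0,n/3)$. So it determines $i$, and there are no repetitions. Thus the four sets have the same cardinality $k_0=O(n^4)$. Since the chosen integers are even,
\begin{equation}\label{consec}
\text{no member of any $M_\nu$ is divisible by a product $y_sy_{s+1}$.}
\end{equation}
Let $v_0\in\A_{k_0}$ be a unit vector proportional to $\bigwedge M_1\otimes\dots\otimes\bigwedge M_4$.

\begin{Lemma}\label{limit}
The vector $v_0$ is $\SL(F)$-invariant and has weight $w_0\one$ with $w_0=O(n^3)$. It is a limit of scalar multiples of products of $k_0$ pure elements.
\end{Lemma}

\begin{proof}
The invariance is clear. The weight does not depend on the signs, and for constant signs it is invariant under the shift $s\mapsto s+1$. So it equals $(k_0d/n)\one$.

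For the last claim we use the standard smoothing of a monomial scheme. For $\tau\in\Lambda'_i$ put $\ell_\tau:=y_i+z\sum_{s\in\tau}y_s$, with a parameter $z$. Attach to $\tau$ the pure element $\iota(\ell_\tau^d\otimes u_b)$, where $b$ is defined by $i+\zeta_b\in\tau$, and $b=1$ if there is no such index. For $a\ge|\tau|$,
$$\sum_{\tau'\subset\tau}(-1)^{|\tau\setminus\tau'|}\ell_{\tau'}^{\,a}
=z^{|\tau|}\Big(\frac{a!}{(a-|\tau|)!}\,y_i^{a-|\tau|}y_\tau+O(z)\Big).$$
These sums are a unitriangular transform of the vectors $\ell_\tau^{\,a}$, so they have the same exterior product. In the first factor we take such sums for each $b$ separately, varying only the part of $\tau$ in $i+A$. Hence the product of all these pure elements, over all $i$, is a nonzero constant times a power of $z$ times $v_0+O(z)$.
\end{proof}

Let $P_\nu$ be the orthogonal projector onto the span of $M_\nu$. Then $P_1=P\otimes1_F$ for a projector $P$ on $S^4E$. For $g\in U(n)$ set
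$$\delta(g):=\|gPg^{-1}-P\|_2=\sqrt2\,\|(1-P)gP\|_2.$$

\begin{Lemma}\label{signs}
The signs can be chosen so that for all $g\in U(n)$
\begin{equation}\label{rigid}
\delta(g)\ge c\,n^{3/2}\off(g)-Cn\sqrt{\log n}.
\end{equation}
\end{Lemma}

\begin{proof}
Choose the signs independently and uniformly. We have $P=\bar P+\sum\varepsilon_\kappa D_\kappa$, where $\bar P$ is constant and $D_\kappa$ is diagonal, with entries $\pm\frac12$ at the four monomials of $\kappa$ and zero elsewhere. The $D_\kappa$ are orthonormal. For fixed $g$,
$$\EE\,\delta(g)^2\ge\sum_\kappa\|gD_\kappa g^{-1}-D_\kappa\|_2^2.$$

For an operator $D$ on $S^4E$ define an operator $R(D)$ on $E$ by $\tr_E(R(D)Y)=\tr_{S^4E}(DY)$ for all $Y\in\mathfrak{gl}(E)$. The map $R$ is equivariant, and $\|R(D)\|_2\le4\|D\|_1$. With $R_\kappa:=R(D_\kappa^2)$ we get
$$\|gR_\kappa-R_\kappa g\|_2\le4\|gD_\kappa^2g^{-1}-D_\kappa^2\|_1\le8\|gD_\kappa g^{-1}-D_\kappa\|_2.$$
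The matrix $R_\kappa$ is diagonal. Its entries at $i$ and $i+\gamma_{p''}$ are $1$, and the others are at most $\frac12$. Given $s\ne t$, its entries at $s$ and $t$ therefore differ by at least $\frac12$ for at least $m^2(m-1)$ cells. Hence $\EE\,\delta(g)^2\ge c\,n^3\off(g)^2$.

As a function of real variables $\varepsilon_\kappa$, the quantity $\delta(g)$ is convex and $2$-Lipschitz. By Talagrand's inequality \cite[Corollary 4.10]{Le}, such a function of independent signs differs from its median by more than $t$ with probability at most $4e^{-t^2/64}$. So
$$\delta(g)\ge c\,n^{3/2}\off(g)-C-t$$
except with that probability. Take $t=C'n\sqrt{\log n}$ with $C'$ large. Then with positive probability the inequality holds on an $n^{-3}$-net of $U(n)$ in the operator norm, which can be taken to have $e^{O(n^2\log n)}$ points. Both $\delta$ and $n^{3/2}\off$ are $O(n^2)$-Lipschitz, and \eqref{rigid} follows.
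\end{proof}

We fix such signs from now on.

\section{Averaging over the unitary group.}\label{average}

Let $Q_\nu:=\ker P_\nu$. Fix $0<j\le rn$ with $jd\equiv1\pmod n$, and set
$$B:=\textstyle\bigwedge^jQ_1\otimes\dots\otimes\bigwedge^jQ_4\subset\A_j,\qquad k:=k_0+j,$$
$$w_1:=(jd-1)/n\le rd,\qquad w:=w_0+w_1.$$

\begin{Prop}\label{key}
For every unit vector $h\in B\otimes E^*$ of weight $w_1\one$,
$$I:=\int_{U(n)}\det(g)^{-w}\,\langle g(v_0h),v_0h\rangle\,dg\ne0.$$
\end{Prop}

Since $v_0h$ has weight $w\one$, the integrand is a function on $U(n)/T$. Let $\mathfrak p$ be the space of skew-Hermitian matrices with zero diagonal, and set
$$\mathcal U:=\{X\in\mathfrak p:\|X\|_2\le n^{-1/3}\}.$$
The norm $\|\cdot\|_2$ is submultiplicative. So the inverse function theorem applies to $(X,Y)\mapsto\log(e^Xe^Y)$ on a ball in $\mathfrak p\oplus\operatorname{Lie}T$, with radius and bounds independent of $n$. Also, every $g\in U(n)$ satisfies $\|gt-1\|_2\le\sqrt2\off(g)$ for some $t\in T$. It follows that $X\mapsto e^XT$ embeds $\mathcal U$ in $U(n)/T$, and that $\off(g)\ge c\,n^{-1/3}$ outside the image.

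Accordingly $I=I_{\rm far}+I_{\rm near}$. We estimate the two parts uniformly in $h$.

\subsection{The case $g$ is far from $T$.}

Here \eqref{rigid} gives $\|(1-P_1)gP_1\|_2^2\ge c\,n^{7/3}$. Expand $h$ in the normalized monomial basis of $B\otimes E^*$, which has $e^{O(n\log n)}$ elements. Each resulting matrix coefficient is a product of minors of unitary matrices. The minor coming from $S_1$ is $\det(P'gP'')$, where $P',P''\ge P_1$ are coordinate projectors of rank $k_0+j$. Applying $z\le e^{z-1}$ to the squares of the singular values, we get
$$|\det(P'gP'')|^2\le\exp\big(-\|(1-P')gP''\|_2^2\big)\le\exp\big(j-\|(1-P_1)gP_1\|_2^2\big).$$
The other minors have modulus at most $1$. Hence
\begin{equation}\label{far}
|I_{\rm far}|\le\exp(-c\,n^{7/3}).
\end{equation}

\subsection{The case $g$ is close to $T$.}

For a complex matrix $Y$ of small operator norm put
$$\Gamma(Y):=\sum_{\nu=1}^4\log\det(P_\nu e^YP_\nu)=\sum_{l\ge1}\Gamma_l(Y).$$
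The determinants are taken on the images of the $P_\nu$, and $\Gamma_l$ is homogeneous of degree $l$. Each $\Gamma_l$ is invariant under conjugation by $T$. On $\mathfrak p$ we have $\Gamma_1=0$ and $\Gamma(-X)=\overline{\Gamma(X)}$. So $\Gamma_l$ is real there for even $l$ and imaginary for odd $l$. Moreover,
$$q(X):=-\Gamma_2(X)=\frac12\sum_\nu\|(1-P_\nu)XP_\nu\|_2^2=\sum_{s<t}q_{st}|X_{st}|^2,$$
where the last form follows from $T$-invariance.

\begin{Lemma}\label{taylor}
We have $c\,n^3\le q_{st}\le Cn^3$, and
$$|\Gamma_l(Y)|\le C^ln^3\|Y\|_2^2\,\|Y\|^{l-2}\quad(l\ge2),\qquad
\|\nabla\Gamma_4(Y)\|_2\le Cn^3\|Y\|_2\,\|Y\|^2.$$
\end{Lemma}

\begin{proof}
At most $w_0=O(n^3)$ members of $M_\nu$ are divisible by a given variable. The operators $E_{st}P_\nu$ with $s\ne t$ are orthogonal to each other and to the diagonal operators. Hence
\begin{equation}\label{hs}
\|YP_\nu\|_2,\ \|P_\nu Y\|_2\le Cn^{3/2}\|Y\|_2 .
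\end{equation}
This bounds $q_{st}$ from above. For $X=E_{st}-E_{ts}$ we have $\delta(e^X)\le\|[X,P]\|_2\le2\sqrt{q_{st}}$, and \eqref{rigid} gives the lower bound.

The polynomial $\Gamma_l$ is a linear combination of traces $\tr(P_\nu Y^{l_1}P_\nu\cdots Y^{l_p}P_\nu)$ with $l_i\ge1$ and $\sum l_i=l$. The absolute values of the coefficients add up to at most $C^l$. Estimate the first and the last $Y$ by \eqref{hs}, and the others in the operator norm. This gives the bound for $\Gamma_l$.

The derivative of $\Gamma_4$ in a direction $Y'$ consists of such traces with one $Y$ replaced by $Y'$. Commute $Y'$ to the right until it meets a $P_\nu$, using $\|[Y',Y]\|_2\le2\|Y'\|_2\|Y\|$ for the extra terms. Then estimate this factor, and one further factor adjacent to a $P_\nu$, by \eqref{hs}.
\end{proof}

For $X\in\mathcal U$ let $G_\nu$ be the operator on $Q_\nu$ which is the Schur complement of the block $P_\nu e^XP_\nu$ in $e^X$. The formula for a block determinant shows that the integrand at $e^X$ equals $e^{\Gamma(X)}\Theta(X)$, where
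$$\Theta(X):=\big\langle\big(\textstyle\bigwedge^jG_1\otimes\dots\otimes\bigwedge^jG_4\otimes e^X\big)h,\,h\big\rangle.$$
Let $J(X)$ be the Jacobian of $X\mapsto e^XT$.

\begin{Lemma}\label{factors}
On $\mathcal U$ we have
$$|\Theta(X)-1|\le C\|X\|_2+e^{Cn\|X\|^2}-1,\qquad\log J(X)=J_2(X)+O(n\|X\|_2^2\|X\|),$$
where $J_2$ is a real quadratic form with $|J_2(X)|\le Cn\|X\|_2^2$.
\end{Lemma}

\begin{proof}
Let $X_\nu$ be the compression of $X$ to $Q_\nu$. Then $G_\nu=e^{X_\nu}+O(\|X\|^2)$, and $e^{X_\nu}$ is unitary. Since $j=O(n)$, replacing each $G_\nu$ by $e^{X_\nu}$ changes $\Theta$ by at most $e^{Cn\|X\|^2}-1$. The new operator is the exponential of the compression to $B\otimes E^*$ of the action of $X$ on $\A_j\otimes E^*$. So it moves $h$ by at most $\|Xh\|$.

The vectors $E_{st}h$ with $s\ne t$ have distinct weights. They have bounded norms, because the components of $h$ in $\A_j$ have degree at most $w_1+1$ in each variable. Thus $\|Xh\|\le C\|X\|_2$.

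The Jacobian is the determinant of the compression of $(1-e^{-\ad X})/\ad X$ to $\mathfrak p$. The linear term of its logarithm vanishes, since $\ad X$ is skew. The other terms are estimated by $\|\ad X\|\le2\|X\|$ and $\|\ad X\|_2\le2\sqrt n\|X\|_2$.
\end{proof}

Give $\mathfrak p$ the Gaussian probability measure proportional to $e^{-q}$. The real and imaginary parts of the $X_{st}$, $s<t$, are independent, with variances of order $n^{-3}$. Put $\xi:=n\|X\|$. For a unit vector $v$, the variable $\langle Xv,v\rangle$ has variance $O(n^{-3})$. A union bound over a $\frac14$-net of the unit sphere, with at most $9^{2n}$ points, gives a constant $t_0$ such that
\begin{equation}\label{tail}
\operatorname{Prob}(\xi>t)\le e^{-cnt^2}\qquad(t\ge t_0).
\end{equation}
In particular each moment of $\xi$ is bounded. Note also that $n\|X\|_2^2\le\xi^2$.

\begin{Lemma}\label{clt}
The real random variable $\Gamma_4+J_2$ has bounded mean and variance $O(n^{-2})$. Moreover $\EE\,e^{\Gamma_3}=e^{-\sigma_n^2/2}+o(1)$ for a bounded sequence of real numbers $\sigma_n$.
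\end{Lemma}

\begin{proof}
By Lemmas~\ref{taylor} and~\ref{factors}, $|\Gamma_4+J_2|\le C(\xi^4+\xi^2)$, and the gradient has norm at most $C\sqrt n(\xi^3+\xi)$. The Gaussian Poincar\'e inequality bounds the variance by $Cn^{-3}$ times the mean square of the gradient. This proves the first claim.

By $T$-invariance, $\Gamma_3$ is on $\mathfrak p$ a combination of the monomials $X_{st}X_{tu}X_{us}$ with distinct $s,t,u$. By Lemma~\ref{taylor} their coefficients are $O(n^3)$. Pass to standard real Gaussian coordinates $z_e$, two for each edge of the complete graph on $\Z/n$. Then
$$\Gamma_3=\sqrt{-1}\,\sum K(e,e',e'')\,z_ez_{e'}z_{e''},$$
where $K$ is real, symmetric, supported on triangles, and $O(n^{-3/2})$. So the sum has bounded variance $\sigma_n^2$.

We use the theorem of Nualart and Peccati \cite[Theorem 1]{NP}. It says that Gaussian multilinear forms of a fixed degree, with convergent variances, converge in law to a centred normal variable if all partial contractions of their kernels with themselves tend to zero in $\ell^2$.

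The contraction of $K$ with itself in one index is supported on pairs of triangles with a common edge. It has $O(n^4)$ entries, each $O(n^{-3})$. Two edges of a triangle determine the third, so the contraction in two indices has $O(n^2)$ entries, each $O(n^{-2})$. Both norms are $O(1/n)$. The theorem applies along every subsequence on which $\sigma_n$ converges, and the second claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
We have
$$I_{\rm near}=\mathcal Z\cdot\EE\big[e^{\Gamma+q}J\,\Theta;\ X\in\mathcal U\big],\qquad
\mathcal Z:=\frac{\int_{\mathfrak p}e^{-q}}{\operatorname{vol}(U(n)/T)}.$$
The volume in the denominator is $\prod_{i<n}(2\pi)^i/i!$, so $\mathcal Z\ge\exp(-Cn^2\log n)$.

On $\mathcal U$ we have $n\|X\|_2^2\le n^{1/3}$, and $\Gamma_3$ is imaginary. Lemmas~\ref{taylor} and~\ref{factors} therefore give
$$|e^{\Gamma+q}J\,\Theta|\le C\exp(Cn^{1/3}\xi^2).$$
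By \eqref{tail}, the event $\xi>t_0$ contributes $o(1)$ to the expectation.

The event $\xi\le t_0$ lies in $\mathcal U$ and has probability $1-o(1)$. On it $\Gamma_4+J_2$ is bounded, and
$$\sum_{l\ge5}\Gamma_l=O(1/n),\qquad\log J-J_2=O(1/n),\qquad\Theta=1+O(n^{-1/2}).$$
By Lemma~\ref{clt}, the expectation equals $\exp\big(\EE(\Gamma_4+J_2)-\sigma_n^2/2\big)+o(1)$. Hence $|I_{\rm near}|\ge c\,\mathcal Z$, which exceeds the bound \eqref{far}.
\end{proof}

\begin{Cor}\label{extend}
Let $\lambda\colon B\to E$ be an $\SL(F)$-invariant linear map which sends the space of weight $w_1\one+e_s$ to $\C y_s$ for each $s$, and kills all other weight spaces. Then there is an $\SL(F)$-invariant, $\GL(E)$-equivariant linear map $\Phi\colon\A_k\to E\otimes\det^w$ with $\Phi(v_0b)=\lambda(b)$ for all $b\in B$.
\end{Cor}

\begin{proof}
Let $\Pi$ be the projector of $\A_k\otimes E^*$ onto the subspace where $\GL(E)$ acts by $\det^w$. Equivariant maps $\Phi$ correspond to linear forms that factor through $\Pi$. The map $\lambda$ corresponds to a linear form on the space of weight $w_1\one$ in $B\otimes E^*$. Since $I=\|\Pi(v_0h)\|^2$, the map $h\mapsto\Pi(v_0h)$ is injective on this space. So an equivariant $\Phi$ with the required restriction exists. Averaging it over $SU(F)$ preserves the restriction, because $v_0$ and $\lambda$ are invariant.
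\end{proof}

\section{Construction of the covariant.}\label{cov}

Choose $0<j_0<n$ with $j_0d\equiv1\pmod n$. Since $n$ is prime to $r$, there is $0\le t<r$ such that $r$ divides $j:=j_0+tn$.

Cut the word $y_1y_2\cdots y_{j_0d}$, with indices modulo $n$, into consecutive monomials whose degrees repeat the pattern $a_1,a_2,a_3,a_4$. Since $d$ is prime to $n$, this gives $j_0$ distinct monomials for each $\nu$. Add to them the $tn$ monomials
\begin{equation}\label{extra}
y_sy_{s+1}\,y_{s+2bd}^{\,a_\nu-2},\qquad s\in\Z/n,\quad1\le b\le t,
\end{equation}
and call the resulting set $N_\nu$. The last monomial of the word is $\mu y_1$, where $\mu=\prod_{s\in D}y_s$ and $D=\{2-a_4,\dots,0\}$. Remove it from $N_4$.

Now $N_1,N_2,N_3$ have $j$ members each, and $N_4$ has $j-1$. The product of all of them with $\mu$ has weight $w_1\one$. By \eqref{consec}, none of them and no $\mu y_s$ occurs in the corresponding $M_\nu$.

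\begin{Lemma}\label{two}
Every member of $N_4$ has degree at least two in the variables $y_s$, $s\notin D$.
\end{Lemma}

\begin{proof}
A product of $a_4$ consecutive variables can violate this only if it ends with $y_0$ or $y_1$. Those in $N_4$ end with $y_{pd}$, $0<p<j_0$, and $pd\not\equiv0,1$. In \eqref{extra}, either $s+2bd\notin D$, or both $s$ and $s+1$ lie outside $D$.
\end{proof}

For $\nu=2,3$ let $\lambda_\nu$ be the coefficient of $\bigwedge N_\nu$, a linear form on $\bigwedge^jS_\nu$. Let $\lambda_{4,s}$ be the coefficient of $\bigwedge N_4\wedge\mu y_s$. Let $\lambda_1$ be the projection of $\bigwedge^jS_1$ to its summand $\bigotimes_{p\in N_1}(p\otimes F)\cong F^{\otimes j}$, followed by $\det^{\otimes j/r}$. Define
$$\lambda:=\sum_s(\lambda_1\otimes\lambda_2\otimes\lambda_3\otimes\lambda_{4,s})\,y_s\colon\ \A_j\to E.$$
Its restriction to $B$ satisfies the assumptions of Corollary~\ref{extend}; let $\Phi$ be the resulting map. Both $\lambda(b)$ and $v_0b$ depend only on the projection of $b$ to $B$. So $\Phi(v_0b)=\lambda(b)$ for all $b\in\A_j$.

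\begin{Lemma}\label{dominant}
Let $b_0$ be a product of $j-1$ general pure elements, and let $u\in F$ be general. Then the map $\Psi\colon E\to E$, $x\mapsto\lambda(b_0\,\iota(x^d\otimes u))$, has nonzero Jacobian determinant.
\end{Lemma}

\begin{proof}
Write $\Psi=\theta\Psi_0$, where the scalar $\theta$ is the product of the values of $\lambda_1,\lambda_2,\lambda_3$, and $\Psi_0$ comes from the $\lambda_{4,s}$. The vectors $\ell^4\otimes u$ span $S_1$, and the powers $\ell^{a_\nu}$ span $S_\nu$ for $\nu\ge2$. Hence each of the three values is a nonzero polynomial in the data, and so is $\theta$.

Expanding the determinant $\lambda_{4,s}$ along the row of $x$ gives
$$\Psi_0(x)_s=c_s\,\mu(x)\,x_s+\sum_{p\in N_4}c_{s,p}\,p(x),$$
where the monomials are evaluated on the coordinates of $x$. The coefficient $c_s$ is a multinomial coefficient times the minor belonging to $N_4$, so $c_s\ne0$ for general $b_0$.

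At $x=\sum_{s\in D}y_s$ we have $\mu(x)=1$, and by Lemma~\ref{two} the sum vanishes to second order. So the differential of $\Psi_0$ is invertible there. By Euler's identity, the Jacobian determinant of $\Psi$ is $(d/a_4)\theta^n$ times that of $\Psi_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{exists}]
Set $\varphi(f):=\Phi(\iota(f)^k)$. Property (1) is clear. By Lemma~\ref{square},
$$\varphi(f+g)=\varphi(f)+k\,\Phi\big(\iota(f)^{k-1}\iota(g)\big)\qquad(g\in L_x),$$
which gives (2).

Choose $x$ at which the differential of $\Psi$ is invertible. The elements $b\in\A_{k-1}$ with $\Phi(b\,\iota(L_x))=E$ form an open cone, and this cone contains $v_0b_0$. By Lemma~\ref{limit} it contains a product $\iota(f_1)\cdots\iota(f_{k-1})$ of pure elements. These commute and have square zero, so the product equals $\iota(f)^{k-1}/(k-1)!$ for $f=\sum f_p$. This gives (3).

Finally, the invariant equivariant maps $\Phi$ form a vector space defined over $\Q$, and (3) is an open condition on $\Phi$. So $\varphi$ can be chosen over $\Q$.
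\end{proof}

\end{document}
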